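\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\MM}{\mathbb M}
\newcommand{\eps}{\varepsilon}
\newcommand{\TSA}{\mathrm{TSA}}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}

\title{Breaking the locality-five generator on optimal expanders}
\author{Claude}
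\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Goldreich's generator with the predicate $z_1z_2+z_3+z_4+z_5$ is the standard candidate pseudorandom generator of minimal locality. Semi-random refutation breaks it on every hypergraph with $n$ variables and $\widetilde\Omega(n^{3/2})$ edges. With fewer edges, expansion of the hypergraph forces sum-of-squares refutations to have polynomial degree.

We show that the generator can nevertheless be broken in deterministic polynomial time on explicit hypergraphs with $O(n)$ edges and logarithmic girth. The same holds on hypergraphs with $n^c$ edges, for any $1<c<3/2$, whose small sets expand as well as those of a random hypergraph. The algorithm certifies that a random string is at constant relative distance from the range of the generator. It applies to every predicate that becomes affine once its first input is fixed.

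The certificate is the rank of a single matrix. Its rows are grouped by the first variable of each constraint, so that the AND gate only doubles the rank and need not be treated as noise. The analysis rests on a sharp dimension bound for Reed--Solomon Tanner codes on hypergraphs of large girth, for which we give an elementary proof.
\end{abstract}

\tableofcontents

\section{Introduction}

A $k$-uniform hypergraph $H$ with $n$ variables and $m$ ordered edges, together with a predicate $P:\F_2^k\to\F_2$, defines a map
\[
G_{H,P}:\F_2^n\to\F_2^m,\qquad G_{H,P}(x)=\big(P(x_{\omega,1},\dots,x_{\omega,k})\big)_{\omega\in H}.
\]
Here $x_{\omega,i}$ is the value of the $i$-th variable of the edge $\omega$. For $b\in\F_2^m$, let $\val(H,P,b)$ be the largest fraction of the equations $G_{H,P}(x)=b$ that can hold simultaneously. The system is \emph{semi-random} when $H$ is fixed and $b$ is uniform. To \emph{refute} it is to certify that $\val(H,P,b)\le 1-\eta$ for a constant $\eta>0$. An efficient algorithm that refutes most $b$ distinguishes the outputs of $G_{H,P}$ from random strings.

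Goldreich~\cite{Gol00} proposed $G_{H,P}$ as a cryptographic function when $H$ is an expander. Mossel, Shpilka and Trevisan~\cite{MST06} proved that locality at least five is needed for superlinear stretch, and introduced the predicate now called tri-sum-and,
\[
\TSA(z)=z_1z_2+z_3+z_4+z_5 .
\]
On random hypergraphs this generator is believed to be secure for $m\le n^{3/2-\delta}$~\cite{OW14}. Abascal, Guruswami and Kothari~\cite{AGK21} gave a strong refutation algorithm for semi-random $3$-XOR with $\widetilde O(n^{3/2})$ equations. Since $\TSA$ agrees with $z_3+z_4+z_5$ on three quarters of its inputs, their algorithm breaks the generator at that stretch for \emph{every} hypergraph.

What happens below $n^{3/2}$? The lower bounds for semidefinite programming in this range use nothing about $H$ except expansion~\cite{Gri01,Sch08,KMOW17}. It is therefore natural to expect that expansion, or at least large girth, makes the generator secure. Recent work has shown that expansion is not enough for noisy $k$-XOR and for the XOR-MAJ predicate when the arity is large~\cite{BLRS26,HS26}. In the constant-arity construction of~\cite{HS26}, the expansion guarantee is a $1-\eps$ fraction of the arity, and the arity grows as $\eps$ shrinks. This leaves open the predicate of minimal locality, and the hypergraphs of optimal expansion.

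\subsection{Our results}

We show that even logarithmic girth does not make the $\TSA$ generator secure. Our algorithm works for the following class of predicates, which contains $\TSA$ and $k$-XOR.

\begin{definition}
A predicate $P:\F_2^k\to\F_2$ is \emph{pivoted} if both $P(0,\cdot)$ and $P(1,\cdot)$ are affine functions of the remaining $k-1$ inputs.
\end{definition}

\begin{theorem}[Main]\label{thm:main}
For every $k\ge3$ there is an $\eta>0$ such that the following holds for every constant $\Delta$. There is an infinite family of $k$-uniform hypergraphs $H$, constructible in deterministic polynomial time, with $\Delta n\le m\le O(n)$ edges and girth $\Omega(\log n)$. There is also a deterministic polynomial-time algorithm that takes $b\in\F_2^m$ and outputs ``Refuted'' or ``Unknown'', such that:
\begin{enumerate}
\item whenever it outputs ``Refuted'', $\val(H,P,b)\le1-\eta$ for every pivoted predicate $P$;
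\item it outputs ``Refuted'' for all but an $\exp(-\Omega(m))$ fraction of the vectors $b$.
\end{enumerate}
\end{theorem}

Call $H$ \emph{$(s_0,\kappa)$-expanding} if any $s\le s_0$ edges contain at least $\kappa s$ variables. Logarithmic girth implies $(n^{\gamma},k-1-\delta)$-expansion for every $\delta>0$ and some $\gamma>0$ (Lemma~\ref{lem:girth-exp}). The factor $k-1$ is optimal, because $s$ connected edges contain at most $(k-1)s+1$ variables.

At higher densities, the standard union bound gives a random hypergraph with $n^c$ edges the expansion factor $k-c-\delta$. We match this factor.

\begin{theorem}\label{thm:poly}
Let $k\ge3$, $1<c<k/2$ and $0<\delta<1$. For some $\gamma>0$ there is an infinite family of $(n^\gamma,k-c-\delta)$-expanding $k$-uniform hypergraphs with $m=\Theta(n^c)$ edges for which both conclusions of Theorem~\ref{thm:main} hold. They can be sampled in polynomial time with failure probability $o(1)$.
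\end{theorem}

In both theorems the algorithm knows the order in which the construction lists the edges.

\begin{corollary}[The $\TSA$ generator]\label{cor:tsa}
Let $k=5$. Let $H$ come from Theorem~\ref{thm:main}, or from Theorem~\ref{thm:poly} with $c+\delta<3/2$. Then:
\begin{enumerate}
\item any $n^{\Omega(1)}$ output bits of $G_{H,\TSA}$ are jointly uniform, and for every $b$ a sum-of-squares refutation of $G_{H,\TSA}(x)=b$ needs degree $n^{\Omega(1)}$;
\item a deterministic polynomial-time test distinguishes the outputs of $G_{H,\TSA}$ from uniform strings with advantage $1-\exp(-\Omega(m))$, even if fewer than $\eta m$ output bits are flipped adversarially.
\end{enumerate}
\end{corollary}

The constant $\eta$ does not depend on $\Delta$. We can therefore combine the case of $3$-XOR with Feige's XOR principle~\cite{Fei02}.

\begin{corollary}[Semi-random $3$-SAT]\label{cor:sat}
There is an explicit family of $3$-uniform hypergraphs with $O(n)$ edges and girth $\Omega(\log n)$, and a constant $\eta'>0$, with the following property. If the literals are negated at random, then with high probability a polynomial-time algorithm certifies that the resulting $3$-SAT instance has value at most $1-\eta'$. For every choice of negations, a sum-of-squares refutation needs degree $n^{\Omega(1)}$.
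\end{corollary}

\medskip\noindent\textbf{What is not proved.}
We do not lower the $n^{3/2}$ threshold for random hypergraphs, and we do not attack the generator on them. We certify the bound $1-\eta$, rather than $1/2+\eps$. For $\TSA$ the randomness is in the right-hand sides, as the cryptographic application requires, and there are no random negations. The constants are far from practical: for $k=5$ our proof gives $\eta=2^{-60}/7$. The main question left open is whether \emph{every} predicate is insecure on some optimal expander.

\subsection{Related works}

Oliveira, Santhanam and Tell~\cite{OST19} first showed that the choice of expander can matter for Goldreich's generator. Their unconditional attack has quasipolynomial stretch. B{\l}asiok, Lou, Rosen and Sudan~\cite{BLRS26} gave explicit expanders of polylogarithmic arity, with quasipolynomially many edges, on which noisy XOR is easy.

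The closest work is that of Hair and Sahai~\cite{HS26}. They give a randomized construction of $(n^{1-\eps},(1-\eps)k)$-expanding hypergraphs with polynomially many edges and arity $k=O(\eps^{-6})$. On these, a rank test recognizes XOR codewords with a $1/2-\eps$ fraction of errors. They deduce an attack on XOR-MAJ of large constant arity. Their noise tolerance and their range of set sizes are better than ours. Our gains are arity five with the predicate $\TSA$, the optimal expansion factor, logarithmic girth and explicitness.

Zhang and Zhu~\cite{ZZ26} treat linear equations over large prime fields, with logarithmic arity. They also mention a note on noisy three-term equations. We have not seen that note, and it may overlap with the $3$-XOR case of our results. The contribution we claim is the attack on nonlinear predicates at optimal expansion.

The rank tests in~\cite{HS26,ZZ26} and in this paper descend from error-locating pairs~\cite{Pel92}. Tanner codes with Reed--Solomon constraints, in the regime where counting constraints says nothing, were studied by Dinur, Liu and Zhang~\cite{DLZ25} and by Kopparty and Tamo~\cite{KT26}. Chen, Huang, Liu and Tang~\cite{CHLT26} use related Reed--Solomon sheaves on trees to build quantum locally testable codes. We need a sharp bound for hypergraphs of large girth, and we prove it from scratch.

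That proof borrows several classical ideas. The use of Frobenius equations to build covers is due to Lang~\cite{Lang56}. Our equation is modeled on Drinfeld's shtukas, and on the chains of rational curves found in supersingular loci~\cite{KO87}. We bound dimensions with Cartier operators, as in the proof of Christol's theorem~\cite{Chr79}. We obtain girth from free subgroups of matrix groups, following Margulis~\cite{Mar82}.

\section{Overview of our approach}

We first explain the test on a hypergraph that does not expand. Let $q$ be a power of two. Take the points of the grid $\F_q^k$ as edges, and take the lines in direction $i$ as the variables of type $i$. Thus $m=q^k$. For spaces $U,V$ of functions on the grid, consider the bilinear form
\[
B_b(u,v)=\sum_\omega b_\omega\,u(\omega)\,v(\omega),\qquad u\in U,\ v\in V .
\]
Changing one bit of $b$ changes the rank of $B_b$ by at most one. For random $b$, the rank is a constant fraction of $\min(\dim U,\dim V)$. So we obtain a refutation if the rank is much smaller than this on the range of the generator.

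\subsection{Refuting XOR}

A polynomial of degree less than $q-1$ sums to zero over $\F_q$. Suppose $U$ and $V$ consist of polynomials of degree less than $(q-1)/2$ in each variable. Then $B_b=0$ whenever $b$ is a sum of indicators of lines, that is, whenever $b$ is the right-hand side of a satisfiable XOR system. This test tolerates a small constant fraction of errors. Viewed as noise, the AND gate of $\TSA$ has rate $1/4$, which is far too much.

\subsection{Absorbing the AND gate}

We choose the two spaces asymmetrically. Fix constants $\eps\ll\rho^k$ and $\rho\ll1/k$.
\begin{itemize}
\item $V$ consists of the polynomials of degree at most $\rho q$ in each variable, so $\dim V\approx\rho^km$.
\item $U$ consists of the functions of degree at most $\eps q$ in the first variable, with \emph{no condition} in the other variables, so $\dim U\approx\eps m$.
\end{itemize}
The space $U$ is a direct sum over the variables of type $1$. An assignment $x$ therefore splits it as $U_0\oplus U_1$, according to the values of those variables. On $U_z$, the string $G_{H,P}(x)$ acts like the string obtained from the affine predicate $P(z,\cdot)$. The nonlinearity thus costs only a factor of two in the rank.

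The price is that $B_b$ no longer vanishes for XOR systems on types $2,\dots,k$. It does vanish on the subspace $W\subseteq U$ of functions with degree less than $(1-\rho)q-1$ in each of the other variables. The key point is that
\begin{equation}\label{eq:ratio}
\dim W\approx\eps(1-\rho)^{k-1}m,
\end{equation}
so $W$ is almost all of $U$. The rank is then $O(k\rho)\cdot\eps m$ on the range of the generator, and $\Omega(\eps m)$ on random strings.

\subsection{Moving to large girth}

The grid has many small dense subhypergraphs. On a general hypergraph we can define $U,V,W$ in the same way, as Tanner codes. However, counting constraints only gives $\dim W\gtrsim(\eps-(k-1)\rho)m$, which is negative. We need the local rates to \emph{multiply}, as in~\eqref{eq:ratio}, on a hypergraph that locally looks like a tree.

We obtain such a hypergraph as a cover of the grid. The cover is the solution set of a matrix equation $\Psi^\sigma=\Psi A(\xi)$, where $\xi$ ranges over affine $k$-space and $\sigma$ is the Frobenius map. The matrix $A$ is chosen so that two things happen.
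\begin{itemize}
\item Each grid line lifts to curves that meet the covering grid in only $q^2$ points. These curves are the new variables, and they form no short cycles.
\item $A$ is multilinear in $\xi$, however large the cover is. This implies that the cover has about as many low-degree functions per sheet as affine space does.
\end{itemize}
Evaluating these functions gives the required codewords. The geometry appears only in the analysis. The algorithm itself is Gaussian elimination.

\section{Preliminaries}

All our hypergraphs are $k$-partite: the $i$-th variable of each edge has \emph{type} $i$. The \emph{girth} of a hypergraph is half the length of the shortest cycle in its edge--variable incidence graph. We use the following known results.

\begin{fact}[\cite{AHL02}]\label{fact:moore}
A graph with average degree $d\ge2$ and no cycle shorter than $2g$ has at least $(d-1)^{g-1}$ nodes.
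\end{fact}

\begin{fact}[\cite{Gri01,Sch08}]\label{fact:sos}
Fix $\beta>0$. If a $3$-uniform hypergraph is $(s_0,3/2+\beta)$-expanding, then every $3$-XOR system on it has a pseudo-expectation of degree $\Omega(s_0)$ that satisfies all the equations.
\end{fact}

\begin{fact}[\cite{AGK21}, Section 5]\label{fact:2xor}
There is a constant $C$ such that, for a semi-random $2$-XOR instance with $m\ge Cn/\eps^2$ equations, a polynomial-time algorithm certifies with high probability that the value is at most $1/2+\eps$.
\end{fact}

\begin{fact}[Standard, see~\cite{BGR84}]\label{fact:val}
Let $L$ be an algebraically closed field with a non-archimedean absolute value.
\begin{enumerate}
\item All roots of $Z^r+c_1Z^{r-1}+\dots+c_r\in L[Z]$ have absolute value at most $B$ if and only if $|c_j|\le B^j$ for all $j$.
\item (Gauss's lemma.) Fix $\lambda>0$. The power series $\sum_\beta a_\beta w^\beta$ with $|a_\beta|\lambda^{|\beta|}\to0$ form a ring. On this ring, $\max_\beta|a_\beta|\lambda^{|\beta|}$ is a multiplicative non-archimedean norm.
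\end{enumerate}
\end{fact}

We also record that girth implies expansion.

\begin{lemma}\label{lem:girth-exp}
Let $0<\delta<1$, and let $H$ be $k$-uniform with girth at least $g\ge2/\delta$. Every connected set of $s<\frac1{2k}(1+\frac\delta{2k})^{g-1}$ edges contains at least $(k-1-\delta)s+1$ variables.
\end{lemma}

\begin{proof}
Suppose it contains fewer. Its incidence graph is connected and has $ks$ edges and $N<(k-\delta)s+1$ nodes. So it has a cycle, and hence $s\ge g\ge2/\delta$. This gives $N<(k-\delta/2)s$, so the average degree is at least $2+\delta/k$. By Fact~\ref{fact:moore}, $ks\ge N\ge(1+\delta/k)^{g-1}$, a contradiction.
\end{proof}

\section{Reduction to Tanner codes}\label{sec:reduction}

In this section we define the hypergraphs, state the dimension bound (Theorem~\ref{thm:dim}), and derive all our results from it.

\subsection{The hypergraphs}

Let $q\ge\max(k,4)$ be a power of two, and put $Q=q^2$. Choose $\theta\in\F_Q$ with $\theta^q=\theta+1$. This is possible because the trace from $\F_Q$ to $\F_q$ is onto. Define
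\[
N(\alpha)=\begin{pmatrix}\alpha&1\\ \alpha^2&\alpha\end{pmatrix}=\begin{pmatrix}1\\ \alpha\end{pmatrix}\begin{pmatrix}\alpha&1\end{pmatrix},
\qquad
M(\zeta)=\zeta\,N(\theta+1)+\zeta^q\,N(\theta).
\]
Fix distinct $\alpha_1,\dots,\alpha_k\in\F_q$ and write $N_i=N(\alpha_i)$. Since $(\alpha\ \ 1)(1\ \ \alpha')^\top=\alpha+\alpha'$, we have
\begin{equation}\label{eq:N}
N_i^2=0,\qquad\text{and}\qquad N_{i_1}\cdots N_{i_\ell}\ne0\ \text{ if consecutive indices differ.}
\end{equation}
The map $M$ is additive. If $\sigma$ raises each entry to the $q$-th power, then direct calculation gives
\begin{equation}\label{eq:M}
M(\zeta)^\sigma=M(\zeta)+(\zeta+\zeta^{Q})\,N(\theta+1),\qquad \det M(\zeta)=\zeta^{q+1}.
\end{equation}
In particular, $M(\zeta)\in\GL_2(\F_q)$ for every nonzero $\zeta\in\F_Q$.

For $g\ge2$, let $\pi\in\F_q[t]$ be monic and irreducible of degree $g$. Put
\[
R=\F_q[t]/(\pi),\qquad \Gamma=\GL_4(R)\times\F_q^k .
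\]
Let $e_1,\dots,e_k$ be the standard basis of $\F_q^k$. For $i\in[k]$ and $\zeta\in\F_Q$, define
\[
h_i(\zeta)=\big(I+t\,N_i\otimes M(\zeta),\ (\zeta+\zeta^q)e_i\big)\in\Gamma .
\]
By~\eqref{eq:N} and~\eqref{eq:M}, $h_i$ is an injective homomorphism from $(\F_Q,+)$ to $\Gamma$.

\begin{definition}
An \emph{$i$-block} is a coset $\{\omega h_i(\zeta):\zeta\in\F_Q\}$. The hypergraph $H_g$ has edge set $\Gamma$. Its variables of type $i$ are the $i$-blocks, and the $i$-th variable of the edge $\omega$ is the $i$-block containing $\omega$.
\end{definition}

Thus $m=|\Gamma|\le q^{16g+k}$ and $n=km/Q$. For fixed $q$ and $k$, we can construct $H_g$ in time polynomial in $m$.

\begin{lemma}\label{lem:girth}
$H_g$ has girth at least $g$.
\end{lemma}

\begin{proof}
On a cycle, consecutive variables are distinct and lie in a common edge, so they have different types. A cycle through $\ell$ edges therefore gives a relation $h_{i_1}(\zeta_1)\cdots h_{i_\ell}(\zeta_\ell)=1$, where all $\zeta_j\ne0$ and consecutive indices differ. Compute the first component of this product over $\F_q[t]$. It has degree $\ell$, with leading coefficient
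\[
(N_{i_1}\cdots N_{i_\ell})\otimes\big(M(\zeta_1)\cdots M(\zeta_\ell)\big)\ne0 .
\]
So it is not $I$ modulo $\pi$ unless $\ell\ge g$.
\end{proof}

\begin{definition}
For integers $T=(T_1,\dots,T_k)$, let $\cC(T)$ be the space of functions $f:\Gamma\to\F_Q$ with the following property. For all $\omega$ and $i$, the function $\zeta\mapsto f(\omega h_i(\zeta))$ on $\F_Q$ is given by a polynomial of degree at most $qT_i$.
\end{definition}

The local code on an $i$-block is a Reed--Solomon code of rate about $T_i/q$. Setting $T_i=q$ imposes no condition. The next theorem says that these rates multiply. We prove it in Section~\ref{sec:dim}.

\begin{theorem}[Dimension bound]\label{thm:dim}
Let $T_0=4k+1$. If $T_0\le T_i\le q-1$ for all $i\in[k]$, then
\[
\dim\cC(T)\ \ge\ m\left(\prod_{i=1}^k\frac{T_i-T_0}{q}-2q^{-g}\right).
\]
\end{theorem}

\subsection{The refutation algorithm}

Let $\rho$ be the power of $1/2$ with $\frac1{400k}<\rho\le\frac1{200k}$. Put $\eps=(\rho/4)^k$ and $\eta=\eps/7$. Choose $q$ so that $q\ge200T_0/\eps$ and $Q\ge k\Delta$. Then $\rho q$ and $\eps q$ are integers, and $m\ge\Delta n$. Define
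\[
U=\cC(\eps q,q,\dots,q),\qquad V=\cC(\rho q,\dots,\rho q),
\]
\[
W=\cC(\eps q,\ q-1-\rho q,\ \dots,\ q-1-\rho q)\subseteq U .
\]

\begin{mdframed}
\begin{algorithm}[Refuting pivoted systems on $H_g$]\label{alg}\mbox{}
\begin{description}
\item[Given:] A vector $b\in\F_2^\Gamma$.
\item[Output:] ``Refuted'' or ``Unknown''.
\item[Operation:]\mbox{}
\begin{enumerate}
\item Compute bases of $U$ and $V$ by Gaussian elimination over $\F_Q$.
\item Compute the rank of the form $B_b(u,v)=\sum_{\omega\in\Gamma}b_\omega u(\omega)v(\omega)$ on $U\times V$.
\item Output ``Refuted'' if the rank is at least $\eps m/5$, and ``Unknown'' otherwise.
\end{enumerate}
\end{description}
\end{algorithm}
\end{mdframed}

The analysis consists of the following two lemmas.

\begin{lemma}\label{lem:sound}
If $P$ is pivoted and $b=G_{H_g,P}(x)$ for some $x$, then $\rank B_b\le\eps m/25$.
\end{lemma}

\begin{lemma}\label{lem:complete}
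For uniform $b$, we have $\rank B_b\ge\eps m/5$ with probability at least $1-\exp(-\eps m/200)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The girth is $\Omega(\log n)$ by Lemma~\ref{lem:girth}, and Algorithm~\ref{alg} runs in polynomial time. Changing one coordinate of $b$ changes $B_b$ by a form of rank at most one. So if the algorithm outputs ``Refuted'', Lemma~\ref{lem:sound} shows that $b$ differs from every $G_{H_g,P}(x)$ in at least $\eps m/5-\eps m/25>\eta m$ coordinates. The second conclusion is Lemma~\ref{lem:complete}.
\end{proof}

To prove the two lemmas, we first compute the dimensions.

\begin{lemma}\label{lem:dims}
We have $\eps m\le\dim U\le1.001\,\eps m$, $\ \dim W\ge0.984\,\eps m$, and $\dim V\ge\eps m$.
\end{lemma}

\begin{proof}
Our choice of $q$ gives $T_0/q\le\eps/200$, $(T_0+1)/q\le\rho/2$, and $2q^{-g}\le2/Q\le\eps/1000$. The space $U$ is a direct sum of $m/Q$ Reed--Solomon codes of dimension $\eps Q+1$, so $\dim U=m(\eps+1/Q)$. Theorem~\ref{thm:dim} gives
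\begin{align*}
\dim W&\ge m\big(0.995\,\eps\,(1-2\rho)^{k-1}-0.001\,\eps\big)\ge(0.995\cdot0.99-0.001)\,\eps m,\\
\dim V&\ge m\big((\rho/2)^k-0.001\,\eps\big)=(2^k-0.001)\,\eps m.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sound}]
For $z\in\F_2$, define $f_z(\omega)=P(z,x_{\omega,2},\dots,x_{\omega,k})$. Since $P(z,\cdot)$ is affine, $f_z$ is a sum of indicator functions of $i$-blocks with $i\ge2$. (The constant function $1$ is the sum over all $2$-blocks.)

Let $w\in W$ and $v\in V$. On an $i$-block with $i\ge2$, the product $wv$ is a polynomial of degree at most $q(q-1)<Q-1$. It therefore sums to zero over the block. Hence $B_{f_z}$ vanishes on $W\times V$, and
\[
\rank B_{f_z}\le\dim U-\dim W\le0.017\,\eps m .
\]

Let $U_z$ be the subspace of $U$ supported on the $1$-blocks to which $x$ assigns the value $z$. The conditions defining $U$ involve one $1$-block at a time, so $U=U_0\oplus U_1$. On the support of $U_z$ we have $b=f_z$. Thus $B_b$ agrees with $B_{f_z}$ on $U_z\times V$, and
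\[
\rank B_b\le\rank B_{f_0}+\rank B_{f_1}\le0.034\,\eps m.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:complete}]
Let $X$ be $U$ or $V$. Call $J\subseteq\Gamma$ \emph{$X$-free} if the restriction map $X\to\F_Q^J$ is onto. Left multiplication by $\Gamma$ preserves $X$ and is transitive on coordinates. Take an $X$-free set of size $\dim X$. Its random left translate is again $X$-free, and meets a given set $S$ in $|S|\dim X/m$ points on average. Therefore
\begin{equation}\label{eq:dense}
\dim(X|_S)\ge|S|\dim X/m\ge\eps|S|\qquad\text{for all }S\subseteq\Gamma .
\end{equation}

Let $J$ be a maximal set that is both $U$-free and $V$-free. Let $S_X$ be the set of $\omega$ for which evaluation at $\omega$, as a functional on $X$, is a combination of evaluations at points of $J$. Then $\dim(X|_{S_X})\le|J|$, so $|S_X|\le|J|/\eps$ by~\eqref{eq:dense}. Maximality gives $S_U\cup S_V=\Gamma$. Hence $|J|\ge\eps m/2$.

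For $\omega\in J$, choose $u_\omega\in U$ and $v_\omega\in V$ whose restrictions to $J$ are the indicator of $\omega$. Fix $b$ outside $J$. The matrix $(B_b(u_\omega,v_{\omega'}))_{\omega,\omega'\in J}$ is then a fixed matrix plus $\mathrm{diag}(b|_J)$.

Reveal the bits of $b|_J$ one at a time, and maintain a set $J'$ of revealed indices whose principal minor is nonzero. For the next index $\omega$, the minor on $J'\cup\{\omega\}$ is an affine function of $b_\omega$ with nonzero slope. So with conditional probability at least $1/2$ we can add $\omega$ to $J'$. The rank therefore stochastically dominates $\mathrm{Bin}(|J|,1/2)$, whose mean is at least $\eps m/4$. The Chernoff bound finishes the proof.
\end{proof}

\subsection{Polynomial density and the corollaries}

\begin{proof}[Proof of Theorem~\ref{thm:poly}]
Start from $H_g$, constructed with $\Delta=1$, and put $n_1=\lfloor m^{1/c}\rfloor$. For each type, map the variables of that type independently and uniformly to $n_1$ new variables. This gives a hypergraph $H$ with $n=kn_1$ variables and $m=\Theta(n^c)$ edges. Every assignment for $H$ pulls back to an assignment for $H_g$ with the same output. So Algorithm~\ref{alg} has both required properties on $H$, and it remains to prove expansion.

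Let $\gamma>0$ be small, and let $g$ be large. Consider a set of $s\le n^\gamma$ edges that has $p$ connected components in $H_g$. By Lemma~\ref{lem:girth-exp}, applied with $\delta/2$, it contains at least $(k-1-\delta/2)s+p$ variables of $H_g$. Reveal the images of these variables one at a time. If there are fewer than $(k-c-\delta)s$ distinct images, then at least
\[
j=(c-1+\delta/2)s+p\le(c+1)s
\]
of the variables repeat an earlier image. This has probability at most $2^{ks}(ks/n_1)^j$.

Each edge of $H_g$ meets at most $kQ$ others. So a given edge lies in at most $(3kQ)^{s'}$ connected sets of size $s'$, and the number of sets under consideration is at most $m^p(6kQ)^s$. Since $m\le(2n_1)^c$ and $p\le s$, we have $m^p\le2^{cs}n_1^{(c-1)s+p}$. The total failure probability is therefore at most
\[
\sum_{1\le s\le n^\gamma}\Big(C\,(ks)^{c+1}\,n_1^{-\delta/2}\Big)^s
\]
for a constant $C$. This is $o(1)$ if $\gamma<\delta/(2c+2)$.
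\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tsa}]
In both cases $H$ is $(n^\gamma,7/2+\beta)$-expanding for some $\beta,\gamma>0$. Deleting the variables of types $1$ and $2$ leaves an $(n^\gamma,3/2+\beta)$-expanding $3$-uniform hypergraph. So every nonempty set of at most $n^\gamma$ edges has a variable of type $3$, $4$ or $5$ that occurs in it exactly once. The parity of the corresponding outputs is then unbiased, which proves joint uniformity.

Setting all variables of types $1$ and $2$ to zero turns the $\TSA$ system into a $3$-XOR system, to which Fact~\ref{fact:sos} applies. Finally, Algorithm~\ref{alg} is the required test.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
Take $k=3$, and take $\Delta$ large in terms of $\eta$. Let $y_1,y_2,y_3\in\{\pm1\}$ be the values of the literals of a clause, with $+1$ meaning false. The indicator that the clause is violated is $\frac18\sum_{S\subseteq[3]}\prod_{i\in S}y_i$.

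For each nonempty $S$, the products $\prod_{i\in S}y_i$ over all clauses form a semi-random $|S|$-XOR instance. For each of the six sets with $1\le|S|\le2$, Fact~\ref{fact:2xor} certifies that the average of this product is at least $-\eta/6$ for every assignment. (When $|S|=1$, add one dummy variable to every equation.) For $S=[3]$, Algorithm~\ref{alg} certifies that the average is at least $-1+2\eta$. Hence every assignment violates at least an $\eta/8$ fraction of the clauses.

Each clause is implied by the equation $y_1y_2y_3=-1$. So the degree lower bound follows from Lemma~\ref{lem:girth-exp} and Fact~\ref{fact:sos}.
\end{proof}

\section{Bounding the dimension of Tanner codes}\label{sec:dim}

This section proves Theorem~\ref{thm:dim}. We define an algebra $\cA$ of functions on a cover of affine space, together with subspaces $\cA_T$ of functions of bounded degree. We then show that $\cA_T$ is large, and that evaluating its elements gives distinct codewords.

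\subsection{A cover of affine space}

Let $K$ be an algebraic closure of $\F_Q$. For a commutative $K$-algebra $\Lambda$, let $\MM(\Lambda)$ be the ring of $4\times4$ matrices over $\Lambda[t]/(\pi)$. Such a matrix has $16g$ \emph{coordinates} in $\Lambda$, namely the coefficients of $1,t,\dots,t^{g-1}$ in its entries. Let $\sigma$ raise every coordinate to the $q$-th power. Since $\pi\in\F_q[t]$, the map $\sigma$ is a ring endomorphism of $\MM(\Lambda)$.

For $\xi=(\xi_1,\dots,\xi_k)$, put
\[
Y(\xi)=t\sum_i\xi_iN_i,\qquad E(\xi)=I+Y(\xi)\otimes N(0),\qquad
D=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]
Since $N(0)^2=0$, we have $E(\xi)E(\xi')=E(\xi+\xi')$. In particular $E(\xi)^2=I$. Define
\begin{equation}\label{eq:A}
A(\xi)=E(\xi)\,(I\otimes D)\,E(\xi)=I\otimes D+Y(\xi)\otimes I+Y(\xi)^2\otimes N(0).
\end{equation}
Then $A(\xi)^2=I$. Since $N_i^2=0$, the coordinates of $A(\xi)$ are \emph{multilinear} polynomials in $\xi$ over $\F_q$.

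Let $S=K[\xi_1,\dots,\xi_k]$. Let $\cA$ be the $S$-algebra generated by the $16g$ coordinates of an indeterminate matrix $\Psi$, subject to
\begin{equation}\label{eq:lang}
\Psi^\sigma=\Psi A(\xi).
\end{equation}
These relations express the $q$-th power of each coordinate as an $S$-linear combination of the coordinates. Their leading monomials are pairwise coprime. So $\cA$ is a free $S$-module of rank $r=q^{16g}$, with a basis given by the monomials whose exponents are all less than $q$.

A \emph{point} of $\cA$ over a field is a solution $(\xi,\Psi)$ of~\eqref{eq:lang} in that field. Up to sign, the Jacobian of~\eqref{eq:lang} with respect to $\Psi$ is the invertible map $\Psi\mapsto\Psi A(\xi)$. So over an algebraically closed field, every fiber of $\cA$ is reduced and has exactly $r$ points.

We now locate the hypergraph inside this cover. Let $d=\left(\begin{smallmatrix}1&0\\ \theta&1\end{smallmatrix}\right)$ and $d'=d^\sigma=dD$. Both matrices are their own inverses, and $d'N(0)d'=N(\theta+1)$. Substitute $\Psi=\Phi\,(I\otimes d)\,E(\xi)$. Then
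\[
\Psi^\sigma=\Phi^\sigma(I\otimes d')E(\xi^q),\qquad \Psi A(\xi)=\Phi\,(I\otimes d')E(\xi),
\]
where $\xi^q=(\xi_1^q,\dots,\xi_k^q)$. So~\eqref{eq:lang} is equivalent to
\begin{equation}\label{eq:phi}
\Phi^\sigma=\Phi\,\big(I+Y(\xi+\xi^q)\otimes N(\theta+1)\big).
\end{equation}
For $\xi\in\F_q^k$ this says $\Phi^\sigma=\Phi$. The points over the grid $\F_q^k$ are therefore exactly the pairs $(\Phi,\xi)$ in
\[
\overline\Gamma=\Mat_4(R)\times\F_q^k\supseteq\Gamma,\qquad|\overline\Gamma|=rq^k .
\]
In this way each $f\in\cA$ defines a function on $\overline\Gamma$.

For $f\in\cA$, let
\[
\chi_f(Z)=Z^r+c_1Z^{r-1}+\dots+c_r\in S[Z]
\]
be the characteristic polynomial of multiplication by $f$. At any $\xi$, its roots are the values of $f$ on the fiber over $\xi$. Define
\[
\cA_T=\{f\in\cA:\ \deg_{\xi_i}c_j\le jT_i\text{ for all }i,j\}.
\]

There is a second description of this set. Let $L$ be an algebraic closure of $K(\xi_1,\dots,\xi_k)$. For each $i$, fix an absolute value $|\cdot|_i$ on $L$ that extends $|c|_i=2^{\deg_{\xi_i}c}$ on $S$. Call the $r$ points over the tuple of indeterminates $\xi\in L^k$ the \emph{generic points}. By Fact~\ref{fact:val},
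\begin{equation}\label{eq:generic}
f\in\cA_T\iff|f(p)|_i\le2^{T_i}\ \text{ for all $i$ and all generic points $p$.}
\end{equation}
In particular, $\cA_T$ is a vector space over $K$.

The theorem follows from three lemmas.

\begin{lemma}\label{lem:local}
If $f\in\cA_T$ and $\omega\in\Gamma$, then $\zeta\mapsto f(\omega h_i(\zeta))$ is given by a polynomial over $K$ of degree at most $qT_i$.
\end{lemma}

\begin{lemma}\label{lem:inj}
Suppose all $T_i\le q-1$. If $f\in\cA_T$ vanishes on $\overline\Gamma$, then $f=0$.
\end{lemma}

\begin{lemma}\label{lem:count}
If all $T_i>T_0$, then $\dim_K\cA_T\ge r\prod_i(T_i-T_0)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:dim}]
We may assume that all $T_i>T_0$, since otherwise the bound is negative. By Lemmas~\ref{lem:inj} and~\ref{lem:count}, the functions on $\overline\Gamma$ that come from $\cA_T$ form a space of dimension at least $|\overline\Gamma|\prod_i\frac{T_i-T_0}q$. At most a $2q^{-g}$ fraction of the matrices in $\Mat_4(R)$ are singular. So restricting to $\Gamma$ lowers the dimension by at most $2q^{-g}|\overline\Gamma|$.

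By Lemma~\ref{lem:local}, the restrictions satisfy the linear equations that define $\cC(T)$. These equations have coefficients in $\F_Q$, so their solution spaces over $K$ and over $\F_Q$ have the same dimension. Since $|\overline\Gamma|\ge m$, the theorem follows.
\end{proof}

\subsection{Evaluating functions of bounded degree}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
Write $\omega=(\Phi_0,\xi^0)$. For $\zeta\in K$, put
\[
\Phi(\zeta)=\Phi_0\big(I+t\,N_i\otimes M(\zeta)\big),\qquad \xi(\zeta)=\xi^0+(\zeta+\zeta^q)e_i .
\]
We have $\xi(\zeta)+\xi(\zeta)^q=(\zeta+\zeta^Q)e_i$. Using $N_i^2=0$, the right side of~\eqref{eq:phi} equals
\[
\Phi_0\Big(I+t\,N_i\otimes\big(M(\zeta)+(\zeta+\zeta^Q)N(\theta+1)\big)\Big).
\]
By~\eqref{eq:M}, this is $\Phi(\zeta)^\sigma$. So we have a polynomial curve of points of $\cA$. For $\zeta\in\F_Q$, its point is $\omega h_i(\zeta)$.

The restriction of $f$ to this curve is a polynomial $F(\zeta)$ that satisfies
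\[
F^r+\sum_jc_j(\xi(\zeta))\,F^{r-j}=0 .
\]
Here $c_j(\xi(\zeta))$ has degree at most $jqT_i$ in $\zeta$. If $\deg F>qT_i$, then the term $F^r$ has larger degree than all the others, which is impossible.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:inj}]
We show by induction on $i$ that $f$ vanishes at every $K$-point with $\xi_{i+1},\dots,\xi_k\in\F_q$. The case $i=0$ is the hypothesis.

For the inductive step, fix $\xi_1,\dots,\xi_{i-1}\in K$ and $\xi_{i+1},\dots,\xi_k\in\F_q$. Specializing these coordinates turns $\cA$ into a free $K[\xi_i]$-module. By induction, $f$ vanishes on the fiber over each value $\xi_i\in\F_q$. These fibers are reduced, so the coefficients of $f$ in the monomial basis are divisible by $\xi_i^q-\xi_i$.

It follows that the specialization of $c_j$ is divisible by $(\xi_i^q-\xi_i)^j$. Its degree is at most $jT_i<jq$, so it is zero. Thus $\chi_f=Z^r$ on this line, and $f$ vanishes at all points over the line.

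For $i=k$, we conclude that $f$ vanishes on every fiber. Its coefficients in the monomial basis then vanish on $K^k$, so $f=0$.
\end{proof}

\subsection{Counting functions of bounded degree: Proof of Lemma~\ref{lem:count}}

For very large $T$ the dimension of $\cA_T$ is easy to estimate, but the meaning of ``very large'' depends on $g$. We remove this dependence by writing each function in terms of $q$-th powers of functions of smaller degree. The first step is a bound on Taylor coefficients that does not depend on $g$.

\begin{lemma}\label{lem:taylor}
Let $p=(\xi,\Psi)$ be a generic point, and let $w=(w_1,\dots,w_k)$ be new indeterminates. There is a $K$-algebra homomorphism $\tau:\cA\to L[[w]]$ such that $\tau(\xi_l)=\xi_l+w_l$ for all $l$, and $\tau(f)$ has constant term $f(p)$ for all $f$. Moreover, if $f\in\cA_T$ and $\tau(f)=\sum_\beta a_\beta w^\beta$, then
\[
|a_\beta|_i\le2^{T_i+4|\beta|}\qquad\text{for all $i$ and $\beta$.}
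\]
\end{lemma}

\begin{proof}
Define matrices in $\MM(L[[w]])$ by $G_0=I$ and $G_{j+1}=A(\xi)\,G_j^\sigma\,A(\xi+w)$. Since $A(\xi)^2=I$,
\begin{equation}\label{eq:iter}
G_{j+1}-I=A(\xi)\,(G_j-I)^\sigma A(\xi+w)+A(\xi)\big(A(\xi+w)-A(\xi)\big).
\end{equation}
In particular $G_1-G_0$ has no constant term. Also $G_{j+1}-G_j=A(\xi)(G_j-G_{j-1})^\sigma A(\xi+w)$, so $G_{j+1}-G_j$ has no terms of degree less than $q^j$. The sequence therefore converges coefficientwise to a matrix $G$ with constant term $I$, and
\[
A(\xi)\,G^\sigma=G\,A(\xi+w).
\]
Hence $(\Psi G)^\sigma=\Psi A(\xi)G^\sigma=(\Psi G)A(\xi+w)$. So $(\xi+w,\Psi G)$ solves~\eqref{eq:lang}. Let $\tau$ be evaluation at this solution.

Fix $i$. For a power series, put $\|\sum_\beta a_\beta w^\beta\|=\sup_\beta|a_\beta|_i\,2^{-3|\beta|}$. For a matrix, take the maximum of this quantity over its coordinates. This norm is non-archimedean. It is submultiplicative because reduction modulo $\pi$ involves only coefficients in $\F_q$. It also satisfies $\|X^\sigma\|\le\|X\|^q$.

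Since $A$ is multilinear, we have
\[
\|A(\xi)\|\le2,\qquad\|A(\xi+w)\|\le2,\qquad\|A(\xi+w)-A(\xi)\|\le2\cdot2^{-3}.
\]
If $\|G_j-I\|\le1/2$, then~\eqref{eq:iter} gives $\|G_{j+1}-I\|\le\max(4\cdot2^{-q},1/2)=1/2$. By induction, $\|G-I\|\le1/2$.

Thus $\tau$ takes values in the ring $\cT$ of Fact~\ref{fact:val}(2) with $\lambda=2^{-4}$. Write $\|\cdot\|_\cT$ for the multiplicative norm on this ring. By the Cayley--Hamilton theorem,
\[
\tau(f)^r+\sum_jc_j(\xi+w)\,\tau(f)^{r-j}=0 .
\]
For $f\in\cA_T$ we have $\|c_j(\xi+w)\|_\cT\le2^{jT_i}$. If $\|\tau(f)\|_\cT>2^{T_i}$, then the first term has strictly larger norm than all the others, which is impossible. So $\|\tau(f)\|_\cT\le2^{T_i}$, which is the claimed bound.
\end{proof}

\begin{lemma}\label{lem:cartier}
Let $T'_i=qT_i-(q-1)T_0$ for all $i$. Then $\dim_K\cA_{T'}\le q^k\dim_K\cA_T$.
\end{lemma}

\begin{proof}
Let $\mathcal I=\{0,\dots,q-1\}^k$. The elements of the form $\sum_{\nu\in\mathcal I}\xi^\nu f_\nu^{\,q}$, with $f_\nu\in\cA$, form a subring of $\cA$. It contains $S$, because $K$ is perfect. It contains the coordinates of $\Psi$, because $\Psi=\Psi^\sigma A(\xi)$. So every $f\in\cA$ has this form.

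Now let $f=\sum_\nu\xi^\nu f_\nu^{\,q}\in\cA_{T'}$. We claim that each $f_\nu$ lies in $\cA_T$. Fix a generic point $p$, and write $\tau(f)=\sum_\beta a_\beta w^\beta$ as in Lemma~\ref{lem:taylor}. Modulo $(w_1^q,\dots,w_k^q)$, the series $\tau(f_\nu)^q$ equals the constant $f_\nu(p)^q$. We therefore have the polynomial identity
\[
\sum_{\beta\in\mathcal I}a_\beta w^\beta=\sum_{\nu\in\mathcal I}(\xi+w)^\nu f_\nu(p)^q .
\]
Replace $w$ by $w-\xi$ and compare coefficients of $w^\nu$. This gives
\[
f_\nu(p)^q=\sum_{\beta\in\mathcal I,\ \beta\ge\nu}\binom\beta\nu(-\xi)^{\beta-\nu}a_\beta .
\]
Here $|\xi^{\beta-\nu}|_i\le2^{q-1}$ and $|\beta|\le k(q-1)$. By Lemma~\ref{lem:taylor},
\[
|f_\nu(p)|_i^q\le2^{\,T'_i+4k(q-1)+(q-1)}=2^{qT_i}.
\]
The claim follows from~\eqref{eq:generic}.

We have shown that $\cA_{T'}\subseteq\sum_{\nu\in\mathcal I}\xi^\nu\{f^q:f\in\cA_T\}$. Since $K$ is perfect, each of the $q^k$ summands is a $K$-vector space of dimension at most $\dim_K\cA_T$.
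\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Choose an integer $C$, which may depend on $g$, such that all $r$ basis monomials lie in $\cA_{(C,\dots,C)}$. Let $T'$ be an integer vector with all $T'_i\ge C$. Multiplying the basis monomials by the monomials $\xi^\nu$ with $\nu_i\le T'_i-C$ gives linearly independent elements of $\cA_{T'}$. So $\dim_K\cA_{T'}\ge r\prod_i(T'_i-C)$.

Applying Lemma~\ref{lem:cartier} $j$ times replaces $T_i$ by $T_0+q^j(T_i-T_0)$. For all large $j$, we obtain
\[
\dim_K\cA_T\ \ge\ q^{-kj}\,r\prod_{i=1}^k\big(q^j(T_i-T_0)+T_0-C\big).
\]
Letting $j\to\infty$ gives $\dim_K\cA_T\ge r\prod_i(T_i-T_0)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:dim}, and hence of all the results stated in the introduction.

\begin{thebibliography}{KMOW17}
\bibitem[AGK21]{AGK21} J.~Abascal, V.~Guruswami and P.~K. Kothari. Strongly refuting all semi-random Boolean CSPs. SODA 2021.
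\bibitem[AHL02]{AHL02} N.~Alon, S.~Hoory and N.~Linial. The Moore bound for irregular graphs. \emph{Graphs and Combinatorics} 18, 2002.
\bibitem[BGR84]{BGR84} S.~Bosch, U.~G\"untzer and R.~Remmert. \emph{Non-Archimedean Analysis}. Springer, 1984.
\bibitem[BLRS26]{BLRS26} J.~B{\l}asiok, P.~Lou, A.~Rosen and M.~Sudan. Expanders meet Reed--Muller: easy instances of noisy $k$-XOR. FOCS 2026. arXiv:2604.04188.
\bibitem[CHLT26]{CHLT26} Y.~Chen, M.~M.-Y. Huang, Y.~Liu and E.-C. Tang. Cubical sheaf complexes with constant expansion with applications to asymptotically good qLTCs. arXiv:2609.28028.
\bibitem[Chr79]{Chr79} G.~Christol. Ensembles presque p\'eriodiques $k$-reconnaissables. \emph{Theoretical Computer Science} 9, 1979.
\bibitem[DLZ25]{DLZ25} I.~Dinur, S.~Liu and R.~Y. Zhang. New codes on high dimensional expanders. CCC 2025.
\bibitem[Fei02]{Fei02} U.~Feige. Relations between average case complexity and approximation complexity. STOC 2002.
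\bibitem[Gol00]{Gol00} O.~Goldreich. Candidate one-way functions based on expander graphs. ECCC TR00-090, 2000.
\bibitem[Gri01]{Gri01} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoretical Computer Science} 259, 2001.
\bibitem[HS26]{HS26} I.~M. Hair and A.~Sahai. Expanding codes with polynomial stretch. arXiv:2604.10479.
\bibitem[KMOW17]{KMOW17} P.~K. Kothari, R.~Mori, R.~O'Donnell and D.~Witmer. Sum of squares lower bounds for refuting any CSP. STOC 2017.
\bibitem[KO87]{KO87} T.~Katsura and F.~Oort. Families of supersingular abelian surfaces. \emph{Compositio Mathematica} 62, 1987.
\bibitem[KT26]{KT26} S.~Kopparty and I.~Tamo. Algebraic expander codes. arXiv:2603.24788.
\bibitem[Lan56]{Lang56} S.~Lang. Algebraic groups over finite fields. \emph{American Journal of Mathematics} 78, 1956.
\bibitem[Mar82]{Mar82} G.~A. Margulis. Explicit constructions of graphs without short cycles and low density codes. \emph{Combinatorica} 2, 1982.
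\bibitem[MST06]{MST06} E.~Mossel, A.~Shpilka and L.~Trevisan. On $\eps$-biased generators in $\mathrm{NC}^0$. \emph{Random Structures \& Algorithms} 29, 2006.
\bibitem[OST19]{OST19} I.~C. Oliveira, R.~Santhanam and R.~Tell. Expander-based cryptography meets natural proofs. ITCS 2019.
\bibitem[OW14]{OW14} R.~O'Donnell and D.~Witmer. Goldreich's PRG: evidence for near-optimal polynomial stretch. CCC 2014.
\bibitem[Pel92]{Pel92} R.~Pellikaan. On decoding by error location and dependent sets of error positions. \emph{Discrete Mathematics} 106/107, 1992.
\bibitem[Sch08]{Sch08} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. FOCS 2008.
\bibitem[ZZ26]{ZZ26} Z.~Zhang and J.~Zhu. Refuting the noisy $k$-LIN conjecture. arXiv:2612.38101.
\end{thebibliography}

\end{document}
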